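\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{para}{}[section]
\newtheorem{thm}[para]{Theorem}
\newtheorem{prop}[para]{Proposition}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[para]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\orb}{\pi_1^{\mathrm{orb}}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{A universal commensurability class of knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a hyperbolic $3$-orbifold that is covered by the complements of infinitely many knots in every closed, orientable $3$-manifold. Each of these knot complements has a hidden symmetry that is a hidden extension of a symmetry of an incompressible surface.
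\end{abstract}

\maketitle

Two hyperbolic $3$-manifolds are \textit{commensurable} if they share a finite cover. Among link complements this relation is very flexible. Following Thurston's discovery of universal links, Hilden--Lozano--Montesinos showed that every closed, orientable $3$-manifold branches over the figure-eight knot \cite{HLM}. Each therefore contains a link whose complement lies in one fixed commensurability class.

Knots have been expected to behave differently. The figure-eight is the only arithmetic knot in $S^3$ \cite{Reid}, and Baker--Reid found obstructions to arithmetic knots in other manifolds \cite{BR}. Reid--Walsh conjectured that a commensurability class contains at most three knot complements in $S^3$ \cite{RW}. Boileau--Boyer--Cebanu--Walsh proved this in the absence of \textit{hidden symmetries}, that is, isometries between finite covers that do not descend to the knot complement \cite{BBCW}. Neumann--Reid had asked whether any knots have these besides the figure-eight and the two dodecahedral knots \cite{NR}. DeBlois--Gharagozlou--Hoffman recently found four more \cite{DGH}.

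Our main result is that knots are as flexible as links in this respect.

\theoremstyle{plain}
\newcommand\Universal{There is a finite-volume hyperbolic $3$-orbifold $\mathcal{O}$, with a single cusp of type $(3,3,3)$, that has the following property. For every closed, connected, orientable $3$-manifold $Y$ and every sufficiently large prime $n\equiv 1 \pmod 3$, there is a knot $K\subset Y$ such that $Y-K$ covers $\mathcal{O}$ with degree $12n$.}
\newtheorem*{UnivThm}{Theorem \ref{universal}}
\begin{UnivThm}\Universal\end{UnivThm}

So one commensurability class contains infinitely many knot complements in each closed, orientable $3$-manifold. The case $Y=S^3$ contradicts the Reid--Walsh conjecture, and by \cite{Reid} it also shows that $\mathcal{O}$ is not arithmetic.

Chesebro--DeBlois proposed looking for hidden symmetries by extending symmetries of surfaces \cite{CD}. If $\phi$ is a self-homeomorphism of a surface $S\subset M$, a \textit{hidden extension} of $\phi$ is a hidden symmetry of $M$ that lifts $\phi$ on some component of the preimage of $S$. They found examples in link complements and asked whether there is one in a knot complement in $S^3$. There is.

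\newcommand\HiddenExt{The knots of Theorem \ref{universal} can be chosen so that each complement contains a closed, embedded, incompressible surface of genus four with a free symmetry of order three that has a hidden extension.}
\newtheorem*{HidThm}{Theorem \ref{hidden}}
\begin{HidThm}\HiddenExt\end{HidThm}

The nearest precedent we know for this is in \cite{DGH}, where some of the new knots are related by mutation along a closed surface.

In Section \ref{branched} we prove a version of Theorem \ref{universal} for \textit{branched} covers of the Bianchi orbifold beneath the figure-eight knot complement. Section \ref{unbranching} removes the branching. Its key is a simple closed curve in the orbifold that has two lifts bounding disks once the knot is filled in, although other lifts do not even close up. Commutators of this curve can imitate the meridian of a branch curve. In Section \ref{geometry} we make the resulting orbifold hyperbolic.

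Several tools are adapted from earlier work. Performing surgery by twisting a branch locus, and joining its components by a move that the cover does not see, are ideas of Hilden and Montesinos for simple covers \cite{Hilden,Montesinos}. Our commutators combine the construction of Brunnian links with the classical way of producing $3$-cycles in permutation groups. Lemma \ref{gluing} is a variant of Myers' gluing lemma \cite{Myers}.

Our orbifold is not explicit, and our surfaces are not the Conway spheres of \cite{CD}. This leaves two problems.

\begin{problem} Describe explicitly an orbifold satisfying Theorem \ref{universal}. How small can its volume be?\end{problem}

\begin{problem} Find a hyperbolic knot in $S^3$ with an essential Conway sphere on which some mutation has a hidden extension.\end{problem}

\section{Branched covers with one cusp}\label{branched}

The goal of this section is Proposition \ref{assembly}. We fix notation in Section \ref{bianchi}, show in Section \ref{twisting} how to perform surgery on a cover by changing its branch locus, and find suitable surgery diagrams in Section \ref{diagrams}. Section \ref{assembling} puts these together. Manifolds and orbifolds are oriented, monodromy acts on the right, and $[g,h]=ghg^{-1}h^{-1}$.

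\subsection{The Bianchi orbifold}\label{bianchi}
Let $\omega=e^{2\pi i/3}$. The group $G=\mathrm{PSL}_2(\Z[\omega])$ contains
\[ a(z)=z+1,\qquad \rho(z)=\omega z,\qquad \iota(z)=-\omega^2/z,\qquad b=\iota a\iota^{-1}=\left(\begin{smallmatrix}1&0\\-\omega&1\end{smallmatrix}\right). \]
By Riley \cite{Riley}, $\Gamma=\langle a,b\rangle$ has index $12$ in $G$ and uniformizes the figure-eight knot complement, with $a$ and $b$ as meridians. The stabilizer $G_\infty=\langle a,\rho\rangle$ of $\infty$ consists of the maps $z\mapsto\omega^jz+\beta$ with $\beta\in\Z[\omega]$. It meets $\Gamma$ in the translations by $\Z+4\omega\Z$. Removing the orbit of the horoball above height $3$ gives a cover $p\co M_0\to Q_0$ of a compact orbifold with boundary $S^2(3,3,3)$.

Every orbifold $Q$ below has this same boundary. In every cover $N\to Q$ that we consider, branched or not, $N$ is a connected manifold. Its boundary is a torus that covers $\partial M_0$ so that the meridian lifts homeomorphically. We write $\wh N$ for the Dehn filling along this lift, so that the interior of $N$ is a knot complement in $\wh N$. For instance, $\wh M_0=S^3$.

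Call a connected suborbifold $P\subset Q$ \textit{thin} if it is a regular neighborhood of the union of $\partial Q$ with a graph containing the singular locus. Its exterior is a manifold, into which any loop in $Q$ can be pushed. If $P$ misses the branch locus, then its preimage and the filling solid torus together form a handlebody $H(P)\subset\wh N$. We write $|P|$ for the underlying space.

\begin{lemma}\label{seed} There is a thin $P_0\subset Q_0$, whose exterior $B_0$ is a handlebody, and a simple closed curve $c\subset\partial B_0$ such that:
\begin{enumerate}
\item two of the twelve lifts of $c$ to $M_0$ are loops that are null-homotopic in $H_0=H(P_0)$;
\item some lift of $c$ is not a loop; and
\item $c$ has infinite order in $\orb P_0$ and is trivial in $\pi_1|P_0|$.
\end{enumerate}
\end{lemma}

\begin{proof} The open horoball above height $1$ is precisely invariant under $G_\infty$. The point at height $1$ over $0$ has stabilizer $\langle\rho,\iota\rangle$, dihedral of order six. So the vertical segment over $0$ between heights $1$ and $3$ projects to a singular edge that ends at a vertex. Let $P_e$ be the union of a narrow neighborhood of this edge with the image of the shell between heights $2$ and $3$. Then $\orb P_e=G_\infty *_{\langle\rho\rangle}\langle\rho,\iota\rangle$, and the frontier of $P_e$ is $S^2(2,2,3,3)$.

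This frontier is covered by the horosphere at height $2$ with a hole at each point of $\Z[\omega]$, and a tube hanging from each hole down to the unit hemisphere centered below it. On the bottom circle of the tube at $0$, $\iota$ acts in polar coordinates by $\vartheta\mapsto\pi/3-\vartheta$. Let $\delta$ be the following arc. It starts on this circle at $\vartheta=\pi/6$, climbs the tube while turning to $\vartheta=0$, and runs straight to the tube at $1$. It arrives there at $\vartheta=\pi$ and descends while turning to $\vartheta=7\pi/6$.

The $G_\infty$-translates of $\delta$ cross the horosphere along the edges of the triangular lattice, and they descend each tube as six parallel strands. So $\delta$ projects to an embedded arc joining the cone points of order two. The ends of $\delta$ are fixed by $\iota$ and $a\iota a^{-1}$. Hence the boundary $c$ of a neighborhood of the projected arc represents $a\iota a^{-1}\iota=ab^{-1}$ in $\orb P_e$. To obtain $P_0$, add a neighborhood of a graph that misses $c$, contains the rest of the singular locus, and leaves a handlebody as exterior.

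In the preimage of $P_0$, both $a$ and $b$ are freely homotopic to meridians on $\partial M_0$. So the lift of $c$ at the coset $\Gamma$ is trivial in $H_0$. Since $\iota c\iota^{-1}=c^{-1}$, so is the lift at $\Gamma\iota$. This proves (1). Reduction modulo $2$ maps $G$ onto the simple group $\mathrm{SL}_2(\mathbb{F}_4)$. It maps $\Gamma$ to a proper subgroup, since $a$ and $b$ become involutions, and it does not kill $c$. So some conjugate of $c$ lies outside $\Gamma$, proving (2). For (3), $ab^{-1}$ has trace $2+\omega$ and $|P_e|$ is simply connected. \end{proof}

A generic horizontal line $\{\mathrm{Im}\,z=\text{const}\}$ at height $2$ projects to a closed curve $\alpha\subset\partial B_0$ with only double points. Four of its lifts are parallel meridians. Fix a collar $C$ of $\partial B_0$ in $B_0$. Push $\alpha$ up into $C$ so that it becomes a knot, and let $R$ be a narrow neighborhood of this knot. Three of the meridians give solid tori $R_1,R_2,R_3\subset S^3$, each mapping homeomorphically to $R$.

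Each $R_j$ has a spanning disk, made of the vertical annulus beneath it and a meridian disk of the figure-eight knot in $H_0$. Together with a neighborhood of this disk, $R_j$ forms a ball $O_j$ that meets the knot in an unknotted arc. These balls are disjoint. Translation along the cusp gives homeomorphisms $O_1\to O_j$ that commute with $p$ on $R_1$.

\subsection{Twisting the branch locus}\label{twisting}

\begin{dfn} A \textit{model} is a $12$-sheeted cover $N\to Q_0$, branched over a null-homotopic knot $\ell\subset B_0-C$, such that:
\begin{enumerate}
\item it agrees with $p$ over $P_0\cup C$;
\item a meridian of $\ell$ acts as a $3$-cycle, and some longitude acts trivially; and
\item its monodromy group contains $A_{12}$.
\end{enumerate}
A \textit{twisting disk} is an embedded disk $\Delta\subset B_0-C$, made of two meridian disks of $\ell$ and a band that misses $\ell$, whose boundary has trivial monodromy.
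\end{dfn}

Models exist. Let $\ell$ bound a small disk. Cut $M_0$ along the lifts of this disk at $\Gamma$, $\Gamma\rho$ and $\Gamma\rho^2$, and reglue cyclically. The conjugates of the resulting $3$-cycle generate a group whose orbits are blocks for $G$. The stabilizer of the block containing $\Gamma$ includes $a$ and $\rho$. So it includes $G_\infty$, which is transitive. A transitive group generated by $3$-cycles is alternating, so (3) holds.

The preimage of a twisting disk consists of nine disks and a pair of pants $\theta(\Delta)$, which is a union of two disks and three bands. By \textit{twisting along $\Delta$} we mean $+1$ surgery on $\partial\Delta$, framed by $\Delta$. This returns $Q_0$, with a crossing of $\ell$ changed. The cover extends over the surgery, and loops that miss $\partial\Delta$ keep their monodromy, so the result is again a model. The effect on $\wh N$ is $+1$ surgery on the three boundary curves of $\theta(\Delta)$, framed by $\theta(\Delta)$, because the other nine lifts bound disjoint disks.

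\begin{lemma}\label{pants} In any model, every embedded pair of pants $\theta\subset\wh N$ is isotopic to $\theta(\Delta)$ for some twisting disk $\Delta$.\end{lemma}

\begin{proof} Begin with a twisting disk $\Delta$ whose band is short and parallel to $\ell$. Put a base point on the band, and number the sheets so that the bands of $\theta(\Delta)$ lie on sheets $1,2,3$. After an isotopy, $\theta$ has the same two disks as $\theta(\Delta)$ and its bands have the same ends. A band determines a path in the oriented frame bundle $\Fr\,\wh N$. We first change $\Delta$ so that corresponding paths are homotopic, and then we correct the isotopy class.

Let $\calg=\pi_1\Fr(B_0-(C\cup\ell))$. For $g\in\calg$ and a sheet $\sigma$, let $g^\sigma$ be the homotopy class in $\Fr\,\wh N$ of the lift of $g$ at $\sigma$. Say $g$ is \textit{idle} at $\sigma$ if $g^\sigma$ is a trivial loop. A suitably framed meridian $m$ of $\ell$ is idle at the nine sheets it fixes. So every $3$-cycle is induced by a conjugate of $m$ that is idle at all the other sheets.

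We claim that $\calg$ is generated by elements that are each idle at four or more sheets. The frame bundle of $Q_0$ is a manifold with fundamental group $\mathrm{SL}_2(\Z[\omega])$. The kernel of the surjection $\calg\to\mathrm{SL}_2(\Z[\omega])$ is normally generated by $m$ and by small loops around the preimages in $\Fr\,Q_0$ of the edges of the graph defining $P_0$. The latter are idle everywhere. A suitably framed copy of $\alpha$ is idle at four sheets and maps to $\pm a$. The conjugates of $a$ generate $\mathrm{SL}_2(\Z[\omega])$, since $\Z[\omega]$ is Euclidean. The product of $a$ with its conjugates by $\rho$ and $\rho^2$ is the identity, so the conjugates of $-a$ generate as well. This proves the claim.

Let $A<\pi_1\Fr\,\wh N$ consist of the classes $g^1$ for which $g$ fixes sheet $1$ and is idle at $2$ and $3$. If $g$ fixes $1$ and is idle at \textit{any} two other sheets, then $g^1\in A$. Indeed, we may conjugate $g$ by a product of conjugates of $m$ that is idle at $1$ and carries $2$ and $3$ to those sheets.

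By general position, every class in $\pi_1\Fr\,\wh N$ is $g^1$ for some $g$ fixing $1$. Write $g=g_1\cdots g_k$, where $g_i$ is idle on a set $I_i$ of four sheets, and let $\sigma_i$ be the image of $1$ under $g_1\cdots g_i$. If $\sigma_i=1$, let $v_i$ be trivial. Otherwise let $v_i$ be a conjugate of $m$ inducing a $3$-cycle $(\sigma_i\ 1\ \tau_i)$ with $\tau_i\notin I_i\cup I_{i+1}$. Then $g$ is the product of the elements $v_{i-1}^{-1}g_iv_i$. Each of these fixes $1$ and is idle on $I_i-\{1,\sigma_{i-1},\sigma_i\}$. This set has at least two elements, because $\sigma_{i-1}=\sigma_i$ if either lies in $I_i$. Hence $g^1\in A$, and $A$ is the whole group. The same holds for sheets $2$ and $3$. So by inserting a framed loop into the band of $\Delta$, we can give the three bands of $\theta(\Delta)$ the framed homotopy classes of those of $\theta$.

Now $\theta(\Delta)$ and $\theta$ differ by isotopies and passes of one band through another or through itself. It remains to realize one such pass. It is made by pushing a finger along an arc $\eta$ that meets $\theta(\Delta)$ only at its ends. Isotope $\eta$ off the handlebody over $P_0\cup C$, off the preimage of $\ell$, and off the nine disks. Then perturb it so that it projects to an embedded arc $\bar\eta$.

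Three lifts of $\bar\eta$ start on $\theta(\Delta)$, and one of them is $\eta$. We can permute the endpoints of the other two by giving $\bar\eta$ detours around meridians of $\ell$ whose $3$-cycles fix the sheet of $\eta$. Each detour changes $\eta$ only by an isotopy. In this way arrange that the other two lifts end on disks. Passing the band of $\Delta$ through itself along $\bar\eta$ then preserves the monodromy, and changes $\theta(\Delta)$ by exactly the desired pass. \end{proof}

Call a pair of pants \textit{standard} if its disks and its bands $2$ and $3$ lie in a ball, in which the pants is planar except for one full twist in band $3$. We choose this twist so that the boundary curve over bands $2$ and $3$ has surface framing $-1$. Band $1$ may leave the ball and follow any framed knot. In the surgery on a standard pair of pants, the curve over bands $2$ and $3$ is a $0$-framed meridian of the curve over bands $1$ and $3$. These two cancel, leaving only the curve over bands $1$ and $2$. So twisting realizes every integral surgery on $\wh N$, and the Lickorish--Wallace theorem gives:

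\begin{cor}\label{sphere} There is a model with $\wh N=S^3$.\end{cor}

\subsection{Surgery on small knots}\label{diagrams}

\begin{lemma}\label{tiles} Let $\mathcal{X}\subset\mathbb{R}^3$ be a $\Z^2$-invariant regular neighborhood of the square grid in $\mathbb{R}^2$. There are finitely many framed knots in $\mathcal{X}$, each bounding a disk in $\mathcal{X}$ that embeds in $\mathcal{X}/\Z^2$, such that every closed $3$-manifold is obtained by surgery on a link in $S^3$ made of their translates.\end{lemma}

\begin{proof} Every closed $3$-manifold is obtained by integral surgery on the closure of a pure braid (\cite{Lickorish}; see also \cite{PS}). A standard generator of the pure braid group is a full twist of two strands, in front of those between them. It can be removed by blowing up a $\pm1$-framed circle around the two strands. Draw the remaining trivial closed braid as long, narrow rectangles along rows of the grid. Draw the new circles as narrow rectangles along distinct columns. Each of these clasps two rows at its ends and passes over the others, so only finitely many pictures occur at the vertices.

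Now cut each rectangle at the midpoint of every edge it follows. Close up the two ends and link them by a small $0$-framed circle. If the framings of the pieces add up to that of the rectangle, this does not change the surgered manifold: sliding a piece over its neighbor and canceling restores the rectangle. After lengthening the rows, we can give every piece framing $0$ or $\pm1$. \end{proof}

Let $D\subset\C/G_\infty$ be the complement of a small disk about one cone point, and write $S^3=\partial(D\times D^2)$. The other two cone points, crossed with $\partial D^2$, form an unlink $L'$ with meridians $x$ and $y$. Choose $K'$ so that $K'\cup L'$ is the Borromean rings. Then $K'$ represents $[x,y]$. Identify $O_1$ with the complement of a small ball about a point of $K'$, so that the figure-eight knot corresponds to $K'$ and $R_1$ to its exterior. Each component of $L'$ is then null-homotopic in $R_1$.

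For a prime $n\equiv1\pmod 3$, write $n=|\pi|^2$ with $\pi\in\Z[\omega]$. The maps $z\mapsto\omega^jz+\beta$ with $\pi\mid\beta$ form a subgroup $G_\pi$ of index $n$ in $G_\infty$. Let $D_n$ be the preimage of $D$ in the sphere $\C/G_\pi$. Then $V_n=\partial(D_n\times D^2)$ is an $n$-sheeted cover of $S^3$ branched over $L'$. On its set of sheets $\Z[\omega]/\pi$, each of $x$, $y$ and $xy$ acts with order three and one fixed point. The commutator $[x,y]$ acts as a nonzero translation, so \textit{$K'$ has connected preimage}. The preimage of $\partial O_1$ consists of $n$ spheres.

\begin{lemma}\label{diagram} There are disjoint framed knots $\gamma_0,\ldots,\gamma_m$ in $R_1-L'$, unknotted in $O_1$ and joined to $\partial O_1$ by disjoint arcs in $R_1-L'$ called \emph{tails}, with the following property. For each closed $Y$ and all large $n$, $Y$ is obtained from $V_n$ by surgery on a link made of homeomorphic lifts of the $\gamma_j$, whose lifted tails end on distinct spheres.\end{lemma}

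\begin{proof} All but one of the boundary components of the planar surface $D_n$ cover $\partial D$ with degree three. Call the corresponding solid tori of $\partial D_n\times D^2$ \textit{faces}. Surgery on their cores with the product framing gives $\partial(D^+\times D^2)=S^3$, where $D^+$ is the disk obtained by capping them. Let $\gamma_0$ be the $(3,1)$-cable of $\partial D\times\{0\}$, with any tail. It has three lifts to each face, each isotopic to the core. Frame it so that these have the product framing. The lifted tails assign a triple of spheres to each face, and these triples are disjoint.

Let $D_\infty\subset\C$ be the preimage of $D$, and let $I\subset\partial D^2$ be an arc. For large $k$, draw a $k\Z[\omega]$-periodic copy of the square grid in $D_\infty$, avoiding the preimages of the cone points. Perturb it in $D_\infty\times I$ so that its quotient by $k\Z[\omega]$ embeds in $D\times I$. The same then holds for a narrow neighborhood $\mathcal{X}$ of the grid. So the knots of Lemma \ref{tiles} project to unknots $\gamma_1,\ldots,\gamma_m$. A small perturbation makes them disjoint from each other and from $K'$.

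Since $k$ is large, there are holes $e_1,\ldots,e_m$ of $D_\infty$ that are inequivalent under $k\Z[\omega]$. Take a path that runs from the $j$th knot through $D_\infty\times I$ to $e_j$, continues to a lift of $\gamma_0$ over that hole, and then follows its tail. The tail of $\gamma_j$ is a perturbation of the projection of this path.

Given $Y$, the link from Lemma \ref{tiles} and its paths to the holes lie over a bounded disk in $\C$. For large $n$, some $k\Z[\omega]$-translate of this disk embeds in $\C/G_\pi$. This gives a link in $D_n\times I$, which becomes the original link in the ball $D^+\times I$ after surgery on the faces. Its tails end in the triples of distinct faces. So in each face we can choose a lift of $\gamma_0$ whose tail ends on an unused sphere. \end{proof}

\subsection{Assembling the covers}\label{assembling}

In the covers below, the sheets over a base point on $c$ are grouped into $n$ \textit{homes} $\{h\}\times\{1,\ldots,12\}$. Each home has a \textit{type} from a fixed finite set. Let $\Pi$ be the product of one copy of $A_{12}$ for each type. It acts on the sheets of every such cover, each factor acting on all homes of its type. A \textit{local $3$-cycle} is an element of $\Pi$ whose coordinates are each trivial or a $3$-cycle.

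\begin{prop}\label{assembly} There is a link $L\subset B_0$ and a family $\calf$ of covers $N\to Q_0$, branched over $L$ and with sheets grouped as above, such that:
\begin{enumerate}
\item for each closed $Y$ and all large primes $n\equiv1\pmod 3$, some $N\in\calf$ with $n$ homes has $\wh N\cong Y$;
\item over $P_0$ each cover factors through $p$, by a map that takes $(h,\sigma)$ to $\sigma$ and extends to a covering $H(P_0)\to H_0$;
\item each element of $\Pi$ is the monodromy, in all the covers at once, of a loop in $B_0-L$; and
\item each component $L_j$ of $L$ has a longitude that acts trivially in all the covers. It also has a meridian $x_j$ and a local $3$-cycle $v_j$ such that every nontrivial orbit of $\langle x_j,v_j\rangle$ has five elements, on which $x_j$ and $v_j$ act as $3$-cycles.
\end{enumerate}
\end{prop}

\begin{proof} A type consists of a choice of at most one of the knots $\gamma_j$, together with two flags, called $x$ and $y$, each of which is on or off. The handlebody $B_0-C$ can be shrunk onto disjoint handlebodies $U_i$, one for each type $i$. This gives copies $N_i\to Q_0$ of the model from Corollary \ref{sphere}, branched over knots $\ell_i$ that are null-homotopic in $U_i$. Each $\wh N_i=S^3$ contains the balls $O_1$, $O_2$ and $O_3$.

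Given $Y$ and $n$, take the link from Lemma \ref{diagram} and assign a type $i(h)$ to each of the $n$ spheres $h$. The type includes $\gamma_j$ if a tail from a chosen lift of $\gamma_j$ ends on $h$. The flag $x$ is on for exactly one sphere in each $3$-cycle of $x$, and off for the fixed sphere. We treat $y$ in the same way. Take the preimage of $O_1$ in $V_n$, and cap each sphere $h$ with the ball $\wh N_{i(h)}-\mathrm{int}\,O_1$. The result is homeomorphic to $V_n$, and the figure-eight knot has connected preimage in it. The exterior of this knot is a $12n$-sheeted cover of $Q_0$, branched over
\[ L=p(L')\cup\textstyle\bigcup_i\ell_i. \]
The homes are the sets of sheets in the capping balls. We verify (2)--(4) for these covers, then twist to obtain (1).

Property (2) is immediate. A loop that misses $p(O_1)$ acts on each home as it does in the corresponding model. So the conjugates of a meridian of $\ell_i$ by such loops generate the $i$th factor of $\Pi$, giving (3).

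The longitude of $\ell_i$ from its model acts trivially on homes of type $i$. It acts trivially on the others because $\ell_i$ is null-homotopic in $U_i$. The preferred longitudes of the unlink $L'$ act trivially on the sheets over $R_1$. Their projections act trivially on the remaining sheets, which are unbranched over $R$, because they are null-homotopic in $R$.

A meridian of $\ell_i$ acts as a $3$-cycle in each home of type $i$. For the local $3$-cycle in (4), take a $3$-cycle on that type that has one sheet in common with it. The meridian of $p(L')$ corresponding to $x$ moves only the sheets $(h,\sigma)$, where $\sigma$ is the sheet of $R_1$, and it permutes these as $x$ does. Here take a $3$-cycle that moves $\sigma$ on each type whose flag $x$ is on. The same works for $y$. This gives (4).

Now suppose the type $i$ includes $\gamma_j$. Take a pair of pants in $\wh N_i$ that is planar except for full twists in its bands, and realize it by a twisting disk using Lemma \ref{pants}. The monodromy is triply transitive. So we can push out a finger of the band of this disk whose lifts in bands $1,2,3$ arrive from above at the copies of the end of the tail of $\gamma_j$ in $R_1,R_2,R_3$. Continue the finger along the projection of the tail, and then reroute the band once around $p(\gamma_j)$. Call the resulting disk $\Delta_i$. Using parallel copies, we make the $\Delta_i$ disjoint from each other and from $L-\ell_i$.

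Since $\gamma_j$ is unknotted in $O_1$, the rerouting changes bands $2$ and $3$ only by twists inside $O_2$ and $O_3$. So we can choose the original twists to make the pants standard in the ball $\wh N_i-\mathrm{int}\,O_1$, and to make the surviving surgery curve carry the framing of $\gamma_j$.

In an assembled cover, each home of type $i$ gives one pair of pants over $\Delta_i$. It lies in the capping ball, except that band $1$ goes out along a tail, around the chosen lift of $\gamma_j$, and back. These pants account for all the branch points over $\Delta_i$. So every other component over $\Delta_i$ is a disk, and $\partial\Delta_i$ has trivial monodromy. Twisting along all the $\Delta_i$ therefore performs exactly the surgery of Lemma \ref{diagram}, which gives (1). It changes the $\ell_i$ in a way that does not depend on $Y$ or $n$, and it preserves (2)--(4). \end{proof}

\section{Removing the branch locus}\label{unbranching}

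In this section we turn the covers of Proposition \ref{assembly} into unbranched covers of a new orbifold, without changing their fillings. We first use the curve $c$ to build curves that lift just as meridians of a branch locus do. We then reroute $L$ so that these become its meridians.

We enlarge thin suborbifolds by the following operation. Let $z$ be a simple closed curve on the frontier of a thin $P\subset Q_0-L$. Join $z$ to a parallel copy by an arc in the exterior of $P$ that misses $L$, and add a neighborhood of the arc to $P$. The result $P'$ is thin, and $\orb P'=\orb P*\langle t\rangle$. By Proposition \ref{assembly}(3), we may choose the arc so that $t$ acts as any given element of $\Pi$.

The frontier of $P'$ contains simple closed curves representing $[z,t]$ and $[z,tzt^{-1}]$. The first is a band sum of the two copies of $z$. For the second, a neighborhood of the two copies and the arc in the exterior of $P$ is a handlebody, in which the copies are dual to a disk system. So it is $T\times I$ for a one-holed torus $T$, with the copies as basis curves in $T\times\{0\}$ and $T\times\{1\}$. We use $\partial T\times\{1/2\}$. If $z$ has infinite order in $\orb P$ and is trivial in $\pi_1|P|$, then the new curves have the same properties in $P'$.

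\begin{lemma}\label{phantom} Given local $3$-cycles $v_1,\ldots,v_k$, there is a thin $P\supset P_0$ that misses $L$, with disjoint simple closed curves $u_1,\ldots,u_k$ on its frontier, such that in every $N\in\calf$:
\begin{enumerate}
\item $u_j$, suitably based, acts as $v_j$; and
\item every component of the preimage of $u_j$ is null-homotopic in $H(P)$.
\end{enumerate}
Each $u_j$ has infinite order in $\orb P$ and is trivial in $\pi_1|P|$.
\end{lemma}

\begin{proof} In this proof a loop in $P$ is \textit{idle} at a sheet if its lift there is a null-homotopic loop in $H(P)$. This persists when $P$ is enlarged. We will use the following observation repeatedly:
\begin{equation}\label{idle}
\text{if $g$ is idle at $\sigma$ and at $\sigma g'$, then $[g,g']$ and $[g',g]$ are idle at $\sigma$.}
\end{equation}

By Lemma \ref{seed} and Proposition \ref{assembly}(2), $c$ is idle at two sheets $\tau$ and $\tau'$ of each home. It also moves some sheet $\sigma$ of $M_0$ to a different sheet $\sigma'$. Let $t$ act on every home as $(\tau\ \tau'\ \sigma')$. Then $z_0=[c,t]$ is idle at each $(h,\tau)$. It acts by disjoint $3$-cycles
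\[ (h,\tau')\to(h',\sigma)\to(h,\sigma')\to(h,\tau'), \]
where $h'$ is determined by $h$. Next let $t'$ act on every home as $(\tau'\ q\ q')$, with $q,q'\notin\{\tau,\tau',\sigma,\sigma'\}$. Then $z=[z_0,t']$ acts on every home as $(\sigma'\ \tau'\ q')$, and it is still idle at $\tau$.

Say that $z$ is \textit{supported} on $S\subset\{1,\ldots,12\}$ if it acts on every home by one $3$-cycle in $S$ and is idle off $S$. We have a curve supported on eleven sheets, and we now shrink the support. Suppose $|S|\geq7$. Choose $r\in S$ fixed by $z$, and $r'\notin S$. Choose $t$ so that $z'=tzt^{-1}$ is supported on $(S-\{r\})\cup\{r'\}$, with a $3$-cycle that lies in $S-\{r\}$ and shares one sheet with that of $z$. We can make $t$ even by exchanging two fixed sheets. Then $[z,z']$ acts as a $3$-cycle, and by (\ref{idle}) it is supported on $S-\{r\}$. Repeating this, we reach a curve $z$ supported on six sheets.

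For each $j$, use two new parallel copies of $z$ to form $u_j=[z,z']$, where $z'=tzt^{-1}$ and $t$ now depends on the type. On types where $v_j$ is trivial, make the supports of $z$ and $z'$ disjoint. Then $u_j$ is idle on those homes by (\ref{idle}).

On the other types, make the supports meet in a single sheet $r$ that both curves move. By (\ref{idle}), $u_j$ is idle except at $r$, $r_1=rz^{-1}$ and $r_2=r(z')^{-1}$. Let $\xi_1$ be the lift of $z$ from $r_1$ to $r$, and $\xi_2$ the lift of $z'$ from $r_2$ to $r$. The lifts of $u_j$ at $r_1$, $r$ and $r_2$ are homotopic to
\[ \xi_1,\qquad \xi_2^{-1},\qquad \xi_2\xi_1^{-1}, \]
respectively. So $u_j$ permutes these three sheets cyclically, and the closed curve formed by the three lifts is null-homotopic. Conjugating by an element of $\Pi$ makes the monodromy of $u_j$ equal to $v_j$. The final assertion follows from Lemma \ref{seed}(3) by induction. \end{proof}

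\begin{prop}\label{unbranched} There is a compact orbifold $Q_1$ such that each $N\in\calf$ gives an unbranched cover $N_1\to Q_1$, of the same degree, with $\wh N_1\cong\wh N$. Moreover, there is a thin $P\subset Q_1$ with a simple closed curve $s$ on its frontier such that:
\begin{enumerate}
\item in every $N_1$, every lift of $s$ is a loop that is null-homotopic in $H(P)$; and
\item $s$ has infinite order in $\orb P$ and is trivial in $\pi_1|P|$.
\end{enumerate}
\end{prop}

\begin{proof} Apply Lemma \ref{phantom} to the local $3$-cycles $v_j$ of Proposition \ref{assembly}(4), together with the trivial one. This gives $P$, a curve $u_j$ for each component $L_j$, and a curve $s$ with the stated properties.

Let $B$ be the exterior of $P$. Form an abstract manifold $B^+$ by attaching a $2$-handle to $B$ along each $u_j$, and let $J_j$ be its cocore. Each cover extends over $B^+$, branched over $L\cup\bigcup J_j$, by attaching $2$-handles along the components over the $u_j$. By Dehn's lemma these components bound disjoint disks in $H(P)$. So the cover of $B^+$ embeds in $\wh N$, and its complement is $H(P)$ cut along the disks.

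Join each $J_j$ to $L_j$ by an arc, chosen so that the meridians at its ends act as $v_j$ and $x_j$. Take these arcs to be disjoint. A neighborhood of the arc is a ball that meets the branch locus in a trivial braid of two strings. Its preimage is a union of balls: on an orbit of size five, the cross-sectional disk is covered by a connected surface of Euler characteristic $5-2-2=1$.

Replace the trivial braid by one with five half-twists. On each nontrivial orbit we may label the sheets so that $v_j=(1\,2\,3)$ and $x_j=(3\,4\,5)$. Then
\[ (v_jx_j)^2\,v_j\,(v_jx_j)^{-2}=x_j, \]
so the new braid preserves the monodromy. The cover of the boundary sphere thus extends over the new ball, again as a union of balls. This does not change the cover of $B^+$, up to a homeomorphism fixing its boundary. However, $J_j$ and $L_j$ have now merged into one arc $J_j'$ with the same endpoints as $J_j$.

Compare paths running alongside $J_j$ and $J_j'$. The second differs from the first by two passages through the new braid and one trip along $L_j$. A longitude of $L_j$ acts trivially, so the difference acts as a fixed word in $v_j$ and $x_j$. It commutes with $v_j$, and the centralizer of $(1\,2\,3)$ in $A_5$ is the group it generates. So the difference acts as a power of $v_j$, the same on every orbit of every cover. We absorb this power into the framing of $J_j'$.

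Let $B_1$ be the exterior of $\bigcup J_j'$ in $B^+$. The exterior of $\bigcup J_j$ is $B$, so the framings identify $\partial B_1$ with $\partial B$, with $u_j$ as the meridian of $J'_j$. By the previous paragraph, the covers agree under this identification. Set $Q_1=P\cup B_1$. The covers of $P$ and $B_1$ fit together to give an unbranched cover $N_1\to Q_1$. Its filling is the union of $H(P)$, cut along the disks above, with the modified cover of $B^+$. This is homeomorphic to $\wh N$. \end{proof}

\section{Hyperbolicity and hidden extensions}\label{geometry}

The curve $s$ lets us modify $Q_1$ without affecting the filled covers. We prepare for this in Section \ref{drilling} and prove the main theorems in Section \ref{proofs}.

\subsection{Drilling and gluing}\label{drilling}
Call a compact $3$-manifold \textit{excellent} if it has a hyperbolic metric with totally geodesic boundary. Such a manifold is irreducible, $\partial$-irreducible, atoroidal and anannular, and its finite covers are excellent. We use the following consequence of \cite[Theorem 1.1]{Myers} and Thurston's hyperbolization theorem \cite{Thurston}. Let $B$ be a compact, connected $3$-manifold with connected boundary, and let $J$ be a nonempty union of proper arcs in $B$. If $\partial B$ has positive genus, or if $J$ has at least two components, then $J$ is homotopic rel endpoints to a union of arcs with excellent exterior.

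\begin{lemma}\label{gluing} Let a properly embedded surface $\Phi$, with no sphere or disk components, cut a compact $3$-manifold $X$ into $X_1$ and $X_2$. Let $E_i$ be the closure of $\partial X_i-\Phi$. Suppose that $X_1$ is irreducible, that $\Phi$ and $E_1$ are incompressible in $X_1$, that each component of $X_2$ is excellent, and that no component of $E_2$ is a disk or an annulus. Then $\Phi$ is incompressible, $X$ is irreducible and $\partial$-irreducible, and every incompressible torus in $X$ is isotopic into $X_1$.\end{lemma}

\begin{proof} The curves of $\partial\Phi$ are essential in $\partial X_2$, since neither $\Phi$ nor $E_2$ has a disk component. So $\Phi$ and $E_2$ are incompressible in $X_2$. Hence $\Phi$ is incompressible in $X$, and $X$ is irreducible.

Isotope an incompressible torus to meet $\Phi$ minimally. If it still meets $\Phi$, then it meets $X_2$ in incompressible annuli, and each of these is parallel to an annulus in $\partial X_2$. Any component of $E_2$ inside that annulus would itself be an annulus. So the annulus lies in $\Phi$, and we could reduce the intersection. Thus the torus misses $\Phi$, and it lies in $X_1$.

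Suppose $\partial X$ is compressible. Choose a compressing disk whose boundary meets $\partial\Phi$ minimally, and remove its circles of intersection with $\Phi$. Its arcs in $\Phi$ are essential, for otherwise surgery along an outermost one gives a better disk. Its boundary arcs in $E_2$ are essential as well. If the disk meets $\Phi$, consider one of its pieces in $X_2$. The boundary of this piece bounds a disk in $\partial X_2$. An outermost arc of $\partial\Phi$ in that disk shows that one of the arcs just mentioned is inessential. So the compressing disk misses $\Phi$, contradicting the incompressibility of $E_1$ and $E_2$. \end{proof}

Now let $P\subset Q_1$ be any connected suborbifold that contains $\partial Q_1$ and the singular locus, and whose exterior $B$ is connected with connected boundary of genus at least two. Call $P$ \textit{simple} if its preimage in each $N_1$ is irreducible, $\partial N_1$ is incompressible in it, and each incompressible torus in it is parallel to $\partial N_1$. Thin suborbifolds are simple, since their preimages are compression bodies. A family $\gamma$ of disjoint essential curves on $\partial B$ is \textit{busting} if the preimage of $\partial B-\gamma$ is incompressible in the preimage of $P$.

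\begin{lemma}\label{drill} Let $P$ be simple and $\gamma$ busting. Let $J$ be a nonempty union of proper arcs in $B$, with endpoints on $\gamma$, such that $\gamma\cup J$ is connected. After a homotopy of $J$ rel endpoints, a regular neighborhood $W$ of $\gamma\cup J$ in $B$ has simple exterior in $Q_1$. The preimage of this exterior is $\partial$-irreducible, and the preimage of $P$ is $\pi_1$-injective in it.\end{lemma}

\begin{proof} Make the exterior of $J$ in $B$ excellent. The exterior of $W$ in $B$ is homeomorphic to it. Apply Lemma \ref{gluing}, with $X_1$ the preimage of $P$ and $X_2$ the preimage of the exterior of $W$ in $B$. Here $\Phi$ lies over the complement in $\partial B$ of a neighborhood of $\gamma$. The surface $E_1$ consists of $\partial N_1$ and annuli over $\gamma$, which are incompressible because $\gamma$ is busting. The surface $E_2$ covers a connected surface of negative Euler characteristic. \end{proof}

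\begin{lemma}\label{busting} After adding $1$-handles to the thin suborbifold $P$ of Proposition \ref{unbranched}, the curve $s$ belongs to a busting family.\end{lemma}

\begin{proof} Add a $1$-handle if necessary, so that $s$ is nonseparating. Capping the sphere $|\partial Q_1|$ with a ball turns $|P|$ into a handlebody, of genus $g$ say. In it $s$ bounds a disk, by Dehn's lemma. Extend this to a complete disk system, and let $y_2,\ldots,y_g$ be disjoint curves dual to the other disks and disjoint from $s$. They have infinite order in $\pi_1|P|$, and hence in $\orb P$. Together with $y_1=s$ they cut the frontier of $P$ into a sphere with $2g$ holes.

Choose two poles on this sphere, and $2g$ arcs between them that cut it into lunes with one hole each. Add a $1$-handle to $P$ with its feet at the poles, and close up the arcs by parallel strands over the handle. These $2g$ curves and the $y_i$ cut the new frontier into pairs of pants. The group of each is generated by a conjugate of some $y_i$ in $\orb P$ and a loop $t$ that crosses the new handle once. It therefore injects into $\orb P*\langle t\rangle$. \end{proof}

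\subsection{The main theorems}\label{proofs}

\begin{thm}\label{universal}\Universal\end{thm}

\begin{proof} Take $Q_1$, $P$ and $s$ from Proposition \ref{unbranched} and Lemma \ref{busting}. We apply Lemma \ref{drill} three times, to obtain handlebodies $W_1\supset W_2\supset W_3$.

First use the busting family of Lemma \ref{busting}, with enough arcs that $\pi_1W_1$ surjects onto $\orb Q_1$. The curve $s$ lies on $\partial W_1$ and is essential there. The exterior of $W_1$ has $\partial$-irreducible preimage, so $\{s\}$ is busting for it. Next use this family and one arc in $W_1$, chosen to close up to a loop that represents a conjugate of $\rho$. This gives $W_2$, of genus two. It is needed only for Theorem \ref{hidden}. Finally use two parallel copies $s'$ and $s''$ of $s$, and an arc in $W_2$ joining them. This gives $W_3$, also of genus two.

The group $\pi_1W_3$ is generated by two conjugates of $s$, so $W_3$ lifts homeomorphically to every $N_1$. The lifts of $s'$ and $s''$ are null-homotopic in $H(P)$. By Dehn's lemma they bound disjoint disks in the exterior of the preimage of $W_3$ in $\wh N_1$. Each lift of $W_3$, together with neighborhoods of its two disks, is a ball, and these balls are disjoint.

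Let $E$ be an excellent exterior of a two-string tangle in the ball. Form $Q$ from $Q_1$ by replacing $W_3$ with $E$, glued so that $s'$ and $s''$ are the meridians of the strings. Each $N_1$ becomes a cover $N_2\to Q$ of the same degree, in which every lift of $W_3$ is replaced by a copy of $E$. In $\wh N_1$ this replaces each of the balls above by a ball. So $\wh N_2\cong\wh N_1$.

By Lemma \ref{gluing}, with $X_2$ the preimage of $E$, the manifold $N_2$ is irreducible, $\partial$-irreducible and atoroidal. It has nonempty boundary and contains a closed incompressible surface of genus two, so it is not Seifert fibered. Its interior is therefore hyperbolic \cite{Thurston}. By the orbifold theorem \cite{BLP}, so is the interior $\mathcal{O}$ of $Q$. The theorem now follows from Propositions \ref{assembly}(1) and \ref{unbranched}. \end{proof}

\begin{thm}\label{hidden}\HiddenExt\end{thm}

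\begin{proof} Let $F\subset Q$ be a copy of $\partial W_2$, pushed slightly into the exterior of $W_2$. It is incompressible in that exterior. By Lemmas \ref{drill} and \ref{gluing}, its preimage remains incompressible in $N_2$.

Write $\mathcal{O}=\mathbb{H}^3/G_*$. Let $\Gamma_*<G_*$ correspond to $N_2$, and let $\Lambda$ be its normal core. The curve $s$ acts trivially on the sheets, so $\pi_1F$ acts on them through the group generated by a rotation $\rho_*$ of order three in a cusp stabilizer. This rotation acts freely, because $N_2$ is a manifold. Hence
\[ \pi_1F\cap\Gamma_*=\pi_1F\cap\Lambda \]
is normal of index three in $\pi_1F$. The corresponding component $S$ of the preimage of $F$ is a regular three-fold cover of $F$, so it has genus four. Choose $g\in\pi_1F\cap\rho_*\Lambda$. It induces a free symmetry $\phi$ of $S$ of order three. It also induces an isometry of the finite cover $\mathbb{H}^3/\Lambda$, which preserves a homeomorphic lift of $S$ and acts on it as $\phi$.

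If this isometry descended to $\mathbb{H}^3/\Gamma_*$, then $g$, and hence $\rho_*$, would normalize $\Gamma_*$. Identify the translations in the cusp stabilizer containing $\rho_*$ with $\Z[\omega]$. Those in $\Gamma_*$ form a lattice of index $4n$ that contains a unit, namely the meridian. This lattice is not invariant under multiplication by $\omega$. So the isometry is a hidden symmetry, and it is a hidden extension of $\phi$. \end{proof}

\end{document}
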